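\documentclass{article}
\usepackage{amsmath,amssymb}

\def\bbbc{{\mathbb C}}
\def\bbbq{{\mathbb Q}}
\def\bbbz{{\mathbb Z}}
\def\cA{{\cal A}}
\def\cI{{\cal I}}
\def\cM{{\cal M}}
\def\cO{{\cal O}}
\def\cP{{\cal P}}
\def\fg{{\mathfrak g}}
\def\l{{\lambda}}
\def\tr{\mathop{\rm tr}\nolimits}
\def\quot{/\!\!/}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{df}[theorem]{Definition}
\newcommand{\pf}{\noindent\textbf{Proof }}

\title{Automorphic Lie Algebras and Projective Modules\\ over Rings of Invariants.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the Quillen--Suslin theorem does not extend to rings of invariants of complex reductive groups. The ring of joint invariants of a vector and a binary cubic has an explicit family of projective modules of rank two, no two of which are stably isomorphic. The modules are built from an element of an automorphic Lie algebra and are distinguished by a character of this algebra. We prove that projective modules over all rings of invariants of a reductive group are stably free if and only if its identity component is a torus. For a connected group they are all free if and only if the group is a torus.
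\end{abstract}

\section{Introduction}

In this paper we study Serre's problem for rings of invariants. Let $G$ be a complex reductive group, let $B$ be a finite dimensional $G$-module and let $A=\bbbc[B]^G$. Is every finitely generated projective $A$-module free? Equivalently, is every algebraic vector bundle on the quotient $B\quot G$ trivial? For the trivial group this is the theorem of Quillen and Suslin \cite{quillen}, \cite{suslin}. We show that in general the answer is negative. It fails already for the ring
\[ \bbbc[q,u,w,\delta]/(u^2-q^3-\delta w^2) \]
of $SL(2,\bbbc)$-invariants of a vector and a binary cubic, which has a one parameter family of pairwise not stably isomorphic projective modules of rank two (Theorem \ref{cubic}). Neither the rank nor the dimension of this example can be lowered. We then prove that \emph{every} reductive group with non-abelian identity component has a ring of invariants with projective modules that are not stably free, and that no other reductive group has one (Theorem \ref{main}). For connected groups this settles the original question: the answer is positive for all $B$ exactly when $G$ is a torus.

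The setting resembles that of Lombardo and Mikhailov \cite{lm}, whose terminology we adopt. They passed from automorphic functions to functions with values in a Lie algebra, invariant under a group which acts on the argument and on the values at the same time, and they obtained such functions by the group average. In their work a finite group acts on the Riemann sphere. Here a reductive group acts on $B$, the ring of automorphic functions is $A$, and the automorphic Lie algebra consists of equivariant polynomial maps $x:B\to\fg$, where $\fg$ is the Lie algebra of $G$. A suitable $x$ defines a system of linear equations whose invariant solutions form a projective $A$-module. To recognise the module we use the function $\tr(\xi x(\l))$ on the scheme of pairs $(\xi,\l)\in\fg\times B$ with $\xi\l=0$. In our examples this function vanishes at every point of the scheme. It is nevertheless a non-zero nilpotent, and we prove that it is an obstruction to stable freeness.

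The text has the following plan. In the second section we attach projective modules to automorphic matrices and construct the obstruction. In the third section we work out the example of the binary cubic, extend it to other modules of $SL(2,\bbbc)$ and $SO(3,\bbbc)$, and pass to arbitrary groups by means of slices. The Appendix treats groups whose identity component is a torus; it only assembles known results. For non-abelian groups of this last kind, for instance finite ones, we do not decide whether the stably free modules are free.

Two lines of earlier work lead to the problem. The first concerns subrings of polynomial rings. Anderson proved freeness for invariants of finite groups in two variables \cite{and1} and conjectured it for normal rings generated by monomials \cite{and2}. Gubeladze \cite{gub} proved the conjecture, which covers all abelian reductive $G$. Two dimensional quotients $B\quot G$ are of the form $\bbbc^2/\Gamma$ with $\Gamma$ finite \cite{gurjar}, so they are covered by Anderson's theorem. The equality $K_0=\bbbz$ for isolated quotient singularities $\bbbc^n/\Gamma$ is proved in \cite{ps}. Normal graded rings with non-free projective modules are known \cite{srinivas}, and $K_0$ of graded rings has been expressed through differential forms \cite{chww3}. As far as we know, none of the earlier examples has been identified as a ring of invariants of a linear reductive action.

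The second line is the equivariant Serre problem, which asks whether $G$-vector bundles on $B$ are products \cite{bh1}, \cite{kraft1}, \cite{kraft2}. They are products when $G$ is abelian \cite{mmp}, and they always become products after a suitable product bundle is added \cite{bh2}. Counterexamples were found by Schwarz \cite{schwarz}, Knop \cite{knop}, and Masuda and Petrie \cite{mp}; see also \cite{mn}. Our question is the case of this problem in which $G$ acts trivially on the fibre at the origin. In the cited counterexamples it acts non-trivially, and the bundles do not come from $B\quot G$. From \cite{mp} we borrow the presentation of a bundle as the kernel of a surjection between product bundles, together with the idea of working modulo maps that factor through its fibre. The proofs of Lemma \ref{nilp} and Proposition \ref{invertible} adapt arguments of Lenzing \cite{lenzing} and of Bass, Heller and Swan \cite{bhs}.

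\section{Automorphic matrices}

\subsection{Reductive groups, automorphic functions and automorphic matrices}

Let $G$ be a complex reductive group, not necessarily connected. By a $G$-module we mean a finite dimensional rational one, and $\bbbc^r$ always carries the trivial action. We fix a $G$-module $B$, denote its points by $\l$ and put
\[ R=\bbbc[B]\, ,\qquad A=R^G\, .\]
Projective modules are assumed to be finitely generated. Two of them are \emph{stably isomorphic} if they become isomorphic after adding free modules of finite, possibly different, ranks.

\begin{df} Let $F,F'$ be $G$-modules. A polynomial map $X:B\to{\rm Hom}(F,F')$ is an \emph{automorphic matrix} if
\begin{equation}\label{aut}
X(g\l)=g\,X(\l)\,g^{-1}\, ,\qquad g\in G\, ,\quad \l\in B\, .
\end{equation}
The space of such matrices is denoted by $\cM(F,F')$, and $\cM(F)=\cM(F,F)$. The equivariant polynomial maps $B\to\fg$, with the pointwise commutator, form the \emph{automorphic Lie algebra} $\cA_G(B)$.
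\end{df}

An $(R,G)$-\emph{module} is a finitely generated $R$-module with a compatible rational action of $G$. We call it a \emph{bundle} if it is projective over $R$. The modules $R\otimes F$ are bundles, and the morphisms between them are the automorphic matrices. The group average, that is the Reynolds operator, shows that taking invariants is exact. This has the following standard consequences.
\begin{enumerate}
\item Bundles are projective objects in the category of $(R,G)$-modules, and each of them is a direct summand of some $R\otimes F$. By Hilbert's syzygy theorem every $(R,G)$-module has a finite resolution by bundles.
\item Let the orbit of $\l$ be closed, so that its isotropy subgroup $G_\l$ is reductive. Then every $G_\l$-fixed vector in the fibre $\cP(\l)$ of a bundle $\cP$ is the value of an element of $\cP^G$. Indeed, such a vector defines an invariant section over the orbit, which can be extended to $B$ and averaged.
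\end{enumerate}
We shall also use the fact that every non-empty closed $G$-stable subset of $B$ contains a closed orbit.

\subsection{Projective modules over the ring of automorphic functions}

\begin{df} A pair $T\in\cM(F)$, $S\in\cM(\bbbc^r,F)$ is a \emph{unimodular row} if the map $(T(\l),S(\l)):F\oplus\bbbc^r\to F$ is surjective for every $\l\in B$. With such a row we associate the $A$-module
\[ P(T,S)=\{(m,a)\in (R\otimes F)^G\oplus A^r\,|\,Tm+Sa=0\}\, .\]
\end{df}

\begin{prop}\label{descent} The module $P(T,S)$ is projective of rank $r$, and $R\otimes_AP(T,S)$ is the kernel of $(T,S)$ in $R\otimes(F\oplus\bbbc^r)$.
\end{prop}

\pf The kernel $\cP$ is a bundle of rank $r$, and $\cP^G=P(T,S)$. Let the orbit of $\l$ be closed. Then $\cP(\l)\oplus F\cong F\oplus\bbbc^r$ as $G_\l$-modules, so $G_\l$ acts trivially on $\cP(\l)$. Hence invariant sections span the fibre at $\l$. The set of points where they do not span the fibre is closed, $G$-stable and contains no closed orbit, so it is empty. Thus $\cP$ is a quotient of $R\otimes\bbbc^N$ for some $N$, and is therefore isomorphic to the image of an idempotent $e\in\cM(\bbbc^N)$. The entries of $e$ lie in $A$. Consequently $\cP^G\cong eA^N$ and $\cP=R\otimes_A\cP^G$. $\square$

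\begin{lemma}\label{row} Let the columns of $S\in\cM(\bbbc^r,F)$ generate the $A$-module $(R\otimes F)^G$, and let $T\in\cM(F)$. If
\[ T(\l)F+F^{G_\l}=F \]
for every $\l$ with closed orbit, then $(T,S)$ is a unimodular row.
\end{lemma}

\pf The module $(R\otimes F)^G$ is finitely generated, so $S$ exists. If the orbit of $\l$ is closed, the image of $S(\l)$ is $F^{G_\l}$. The closed $G$-stable set on which $(T,S)$ is not surjective thus contains no closed orbit, and is empty. $\square$

\subsection{A trace on automorphic matrices}

Let $J\subset\bbbc[\fg\times B]$ be the ideal generated by the components of the vector $\xi\l$, where $\xi\in\fg$ and $\l\in B$, and let
\[ \cO=\bbbc[\fg\times B]/J\, .\]
It is essential that $J$ is not replaced by its radical. We write $\xi_F$ for the action of $\xi$ on $F$ and define
\begin{equation}\label{theta}
\theta(X)=\tr\big(\xi_F\,X(\l)\big)\ \ {\rm mod}\ J\, ,\qquad X\in\cM(F)\, .
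\end{equation}

\begin{lemma}\label{cyclic} If $X\in\cM(F,F')$ and $Y\in\cM(F',F)$, then $\theta(YX)=\theta(XY)$. In particular $\theta(YX)=0$ when $F'=\bbbc^N$.
\end{lemma}

\pf Differentiating (\ref{aut}) we get $\xi_{F'}X-X\xi_F=dX_\l(\xi\l)$, and the entries of the right hand side belong to $J$. Hence $\tr(\xi_FYX)=\tr(X\xi_FY)\equiv\tr(\xi_{F'}XY)$. If $F'=\bbbc^N$ then $\xi_{F'}=0$. $\square$

Thus, for each $F$, the map $x\mapsto\theta(x_F)$ is a character of the Lie algebra $\cA_G(B)$ with values in $\cO$. The next lemma will be used to show that it does not vanish.

\begin{lemma}\label{multi} Let $B=B_1\oplus\ldots\oplus B_m$. Every $G$-invariant element of $J$ which is linear in $\xi$ and in each $\l_i\in B_i$ has the form
\[ \sum_{i=1}^m\tau_i(\l_1,\ldots,\xi\l_i,\ldots,\l_m)\, ,\]
where the $\tau_i$ are $G$-invariant multilinear forms on $B_1\times\ldots\times B_m$.
\end{lemma}

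\pf The generators of $J$ are multihomogeneous, so the element has such an expression with some multilinear forms $\tau_i$. The expression depends equivariantly on the $\tau_i$, and we can replace them by their group averages. $\square$

\begin{lemma}\label{nilp} If $N\in\cM(F)$ is nilpotent, then $\theta(N)=0$.
\end{lemma}

\pf We first extend $\theta$ to an endomorphism $X$ of any bundle $\cP$. Choose morphisms $i:\cP\to R\otimes F'$ and $p:R\otimes F'\to\cP$ with $pi=1$, and put $\theta(X)=\theta(iXp)$. By Lemma \ref{cyclic} this does not depend on the choices, and the identity $\theta(XY)=\theta(YX)$ remains true.

Now let $X$ be an endomorphism of an arbitrary $(R,G)$-module $M$. Lift it to a chain map $(X_k)$ of a finite resolution of $M$ by bundles, and put
\[ \theta(X)=\sum_k(-1)^k\theta(X_k)\, .\]
The alternating sum vanishes on chain maps of the form $dh+hd$, so it does not depend on the lift. Any two resolutions are homotopy equivalent, so by the cyclic identity it does not depend on the resolution either. If $M'\subset M$ is an $X$-stable submodule, the horseshoe lemma provides a resolution of $M$ with a block triangular lift of $X$. It follows that
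\[ \theta(X)=\theta(X|_{M'})+\theta(X|_{M/M'})\, .\]
Apply this to the finite filtration of $R\otimes F$ by the submodules $\ker N^k$. The map $N$ induces zero on each successive quotient, and hence $\theta(N)=0$. $\square$

\subsection{An obstruction to stable isomorphism}\label{obstruction}

Fix a decomposition of $G$-modules $B=B'\oplus B''$. Every automorphic matrix is a finite sum $X=X_0+X_1+\ldots$, where $X_k$ is automorphic and homogeneous of degree $k$ in the variable $\l'\in B'$.

\begin{prop}\label{invertible} If $U\in\cM(F)$ is invertible, then $\theta(U_0^{-1}U_1)=0$.
\end{prop}

\pf The matrix $U_0=U(0,\l'')$ is invertible, so we may replace $U$ by $U_0^{-1}U$ and assume that $U=1+U_1+\ldots+U_m$ with $m\ge1$. Put $M=R\otimes F$ and consider the endomorphism
\[ W=z^m\,U(z^{-1}\l',\l'')=z^m+z^{m-1}U_1+\ldots+U_m \]
of $M[z]$. As $W$ is monic, its cokernel is the $(R,G)$-module $M\oplus zM\oplus\ldots\oplus z^{m-1}M$. Multiplication by $z$ acts on it by a block companion matrix $N$. All diagonal blocks of $N$ are zero except the last one, which is $-U_1$. Thus $\theta(N)=-\theta(U_1)$.

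The inverse of $U$ is polynomial, so $W$ is invertible on $M[z,z^{-1}]$. Every element of the cokernel is therefore killed by a power of $z$. The cokernel is finitely generated over $R$, so $N$ is nilpotent. By Lemma \ref{nilp}, $\theta(U_1)=0$. $\square$

\begin{theorem}\label{obs} Let $(T,S)$ and $(T',S')$ be unimodular rows with $T,T'\in\cM(F)$ and $T_0=T'_0=1$. If $P(T,S)$ and $P(T',S')$ are stably isomorphic, then
\[ \theta(T_1)=\theta(T'_1)\, .\]
\end{theorem}

\pf Appending a zero column to $S$ adds a free summand of rank one to $P(T,S)$. We may therefore assume that the two modules are isomorphic, and that both $S$ and $S'$ have $r$ columns. By Proposition \ref{descent} the kernels of the two rows are isomorphic bundles. Both rows split, so there is an invertible matrix
\[ U=\left(\begin{array}{cc}\alpha&\beta\\ \gamma&\varepsilon\end{array}\right)\in\cM(F\oplus\bbbc^r)\qquad\mbox{with}\qquad (T,S)\,U=(T',S')\, .\]
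In particular $T\alpha+S\gamma=T'$.

Let $\cI$ be the set of automorphic matrices which factor through some $R\otimes\bbbc^N$. It is closed under sums, under multiplication by automorphic matrices on either side, and under taking homogeneous components. By Lemma \ref{cyclic}, $\theta$ vanishes on the square matrices in $\cI$. Modulo $\cI$ we have $T\alpha\equiv T'$. The components of degrees zero and one give
\[ \alpha_0\equiv1\, ,\qquad \alpha_1\equiv T_1'-T_1\, .\]
The blocks $\beta,\gamma,\varepsilon$ and the identity matrix of $\bbbc^r$ all lie in $\cI$. Hence $U_0\equiv1$, so that $U_0^{-1}\equiv 1$, and
\[ \theta(U_0^{-1}U_1)=\theta(U_1)=\theta(\alpha_1)=\theta(T_1')-\theta(T_1)\, .\]
The left hand side is zero by Proposition \ref{invertible}. $\square$

\section{Explicit construction of non-free modules}

In the first three subsections $G=SL(2,\bbbc)$ and $V=\bbbc^2$ is its standard module, with the invariant form $\omega(v,v')=v_1v_2'-v_2v_1'$. We write $V_k$ for the $k$-th symmetric power of $V$ and $D$ for the diagonal subgroup of $G$, and we put $h={\rm diag}\,(1,-1)$. Elements of $\cA_G(B)$ are regarded as traceless matrices in $\cM(V)$, so that $\theta(x)=\tr(\xi x)$ mod $J$.

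\subsection{Simple example: a vector and a binary cubic}

Let $B=V\oplus V_3^*$. Its points are pairs $\l=(v,f)$, where $f$ is a symmetric trilinear form on $V$. Define a traceless matrix $x=x(v,f)$ by
\[ \omega(a,xa')=f(v,a,a')\, ,\qquad a,a'\in V\, ,\]
and put $q=-\det x$, so that $x^2=q\cdot1$. The function $q$ is a quadratic form in $v$. Hence there is a unique traceless matrix $y=y(f)$ such that $\omega(v,yv)=q$ for all $v$. Both $x$ and $y$ belong to $\cA_G(B)$. Put
\[ w=f(v,v,v)\, ,\qquad u=f(v,v,yv)\, ,\qquad \delta=-\det y\, .\]
For the cubic $v_1^3+v_2^3$ we find
\[ x=\left(\begin{array}{cc}0&-v_2\\ v_1&0\end{array}\right),\quad y=\frac h2\, ,\quad q=-v_1v_2\, ,\quad u=\frac{v_1^3-v_2^3}{2}\, ,\quad \delta=\frac14\, .\]
Multiples of this cubic and their images under $G$ are dense in $V_3^*$. The homogeneous identities
\begin{equation}\label{syz}
f(v,yv,yv)=\delta w\, ,\qquad u^2=q^3+\delta w^2\, ,
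\end{equation}
which are immediate for this cubic, therefore hold for all $(v,f)$. Up to constant factors $w,q,u,\delta$ are the cubic, its Hessian, its cubic covariant and its discriminant. It is classical that they generate the ring of invariants \cite{gy}:
\begin{equation}\label{ring}
A=\bbbc[q,u,w,\delta]/(u^2-q^3-\delta w^2)\, .
\end{equation}

\begin{theorem}\label{cubic} For $t\in\bbbc$ let $P_t$ be the module of all $(a,b)\in A^2$ such that
\begin{equation}\label{Pt}
tw\,a+(tu+q)\,b\equiv0\, ,\qquad (tu-q)\,a+t\delta w\,b\equiv0\qquad ({\rm mod}\ \ 1-t^2q)\, .
\end{equation}
Then $P_t$ is a projective module of rank two over the ring {\rm(\ref{ring})}. The modules $P_s$ and $P_t$ are stably isomorphic only if $s=t$. In particular, as $P_0=A^2$, the module $P_t$ is not stably free for $t\ne0$.
\end{theorem}

\pf Let $S\in\cM(\bbbc^2,V)$ be the matrix with columns $v$ and $yv$, and let $S^\sharp$ be its adjugate. Since $\det S=q$, we have
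\[ (1-tx)(1+tx)+t^2SS^\sharp=1\, .\]
Thus $(1-tx,S)$ is a unimodular row, and $P(1-tx,S)$ is projective of rank two.

We identify this module with $P_t$. The equation $(1-tx)m+av+b\,yv=0$ is equivalent to
\[ (1-t^2q)\,m=-(1+tx)(av+b\,yv)\, .\]
It has a solution $m$ if and only if the right hand side is divisible by $1-t^2q$. The solution is then unique, and hence invariant. Modulo $1-t^2q$ the function $\det S=q$ is a unit. Divisibility can therefore be tested by applying $\omega(v,\cdot)$ and $\omega(yv,\cdot)$. By the first identity in (\ref{syz}), this gives the two congruences (\ref{Pt}). Note that an element of $A$ which is divisible by $1-t^2q$ in $R$ is divisible by it in $A$.

Take $B'=V$ in Section \ref{obstruction}. The matrix $T=1-tx$ has $T_0=1$ and $T_1=-tx$. By Theorem \ref{obs} it remains to prove that $\theta(x)\ne0$. The function $\tr(\xi x)$ is a non-zero invariant, linear in each of $\xi$, $v$ and $f$. There is no non-zero invariant bilinear form on $V\times V_3^*$. By Lemma \ref{multi}, $\tr(\xi x)\not\in J$. $\square$

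Projective modules of rank one over a normal positively graded domain with $\bbbc$ in degree zero are free. All projective modules over $\bbbc[B]^G$ are free when this ring has dimension at most two \cite{and1}, \cite{gurjar}. The example is thus minimal in rank and in dimension. The bundles $R\otimes_AP_t$ are pairwise non-isomorphic $G$-vector bundles on $\bbbc^6$ on whose fibres at the origin $G$ acts trivially.

\subsection{Modules corresponding to an element of the automorphic Lie algebra}

For other $B$ the matrix $1-tx$ need not be part of a unimodular row, because finite isotropy subgroups may act non-trivially on its cokernel. We avoid this by replacing the cokernel with its $n$-th symmetric power.

\begin{lemma}\label{universal} For every $n\ge1$ there are a $G$-module $F$ and an equivariant polynomial map $E:\fg\to{\rm End}\,F$ with $E(0)=1$ and the following properties.
\begin{enumerate}
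\item The determinant of $E(sh)$ on the subspace of $F$ of weight $j$ equals $1-s$ for $j=n$, equals $1+s$ for $j=-n$, and equals $1$ for all other $j$.
\item The linear part $E_1$ of $E$ satisfies $\tr(\xi_FE_1(x))=-n\tr(\xi x)$ for $\xi,x\in\fg$.
\end{enumerate}
\end{lemma}

\pf For $n=1$ take $F=V$ and $E(x)=1-x$. Let $n\ge2$, put $F=V\otimes V_{n-1}$ and let $e_1,e_2$ be the standard basis of $V$. For $x\in\fg$ write $c=1-x$ and consider the maps
\[ V_{n-2}\stackrel{d_2}{\longrightarrow}F\stackrel{d_1}{\longrightarrow}V_n\, ,\]
\[ d_2(p)=e_1\otimes(ce_2)p-e_2\otimes(ce_1)p\, ,\qquad d_1(v\otimes p)=(cv)p\, .\]
They are automorphic matrices on $\fg$, and $d_1d_2=0$. Since $\tr c=2$, the matrix $c$ is never zero, and $d_2$ is injective at every point. Its cokernel is then a bundle, so $d_2$ has an automorphic left inverse $\rho$. Put
\[ \tilde E=(d_1,\rho):F\to V_n\oplus V_{n-2}\, .\]

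Let $x=sh$. Then $ce_1=(1-s)e_1$ and $ce_2=(1+s)e_2$, and all our maps preserve weights. For a weight $j$ of $F$ with $|j|<n$, the weight spaces in $V_{n-2}$, $F$ and $V_n$ have dimensions $1$, $2$ and $1$. In this weight $d_1$ is surjective, because $1-s$ and $1+s$ do not vanish together. Hence $\ker d_1={\rm im}\,d_2$ in this weight, and $\tilde E(sh)$ is invertible there for every $s$. Its determinant is a polynomial without zeros, that is, a constant. In the weights $\pm n$ the spaces are one dimensional and $\tilde E(sh)=(1\mp s)\tilde E(0)$, with $\tilde E(0)\neq0$. Thus $E=\tilde E(0)^{-1}\tilde E$ has the first property.

The function $\tr(\xi_FE_1(x))$ is an invariant bilinear form on $\fg$, so it is a multiple of $\tr(\xi x)$. By the first property the trace of $E_1(h)$ is $\mp1$ in the weights $\pm n$ and is zero in the other weights. The value of the form at $\xi=x=h$ is therefore $-2n$, while $\tr h^2=2$. $\square$

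\begin{theorem}\label{sl2} Let $B=B'\oplus B''$ be an $SL(2,\bbbc)$-module. Suppose that $x\in\cA_G(B)$ is linear in $\l'\in B'$, vanishes on the zero weight space $B^D$, and satisfies $\theta(x)\ne0$. Then there are projective $A$-modules $P_t$, $t\in\bbbc$, such that $P_0$ is free and no two of them are stably isomorphic.
\end{theorem}

\pf Let $n\ge 1$ be a common multiple of the non-zero weights of $B$. Take $F$ and $E$ from Lemma \ref{universal} and put $T(\l)=E(tx(\l))$. We check the condition of Lemma \ref{row}.

The invariant polynomial $\det E(x)$ equals $1+\det x$, because both equal $1-s^2$ at $x=sh$. Hence $T(\l)$ is invertible when $x(\l)$ is nilpotent. Otherwise we move $\l$ along its orbit so that $x(\l)=sh$ with $s\ne0$. Then $G_\l$ centralises $h$, so $G_\l\subset D$. As $x(\l)\neq0$, the point $\l$ is not in $B^D$ and has a non-zero component of some weight $j\ne0$. The order of $G_\l$ divides $j$, and hence divides $n$. Thus $F^{G_\l}$ contains the subspaces of weights $\pm n$, while $T(\l)$ is invertible on all other weight subspaces.

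Lemma \ref{row} gives a unimodular row $(T,S)$, and we put $P_t=P(T,S)$. For $t=0$ we have $T=1$, so $P_0$ is free. Since $x$ is linear in $\l'$, we have $T_0=1$ and $\theta(T_1)=-nt\,\theta(x)$. The statement follows from Theorem \ref{obs}. $\square$

For example, let $B=V_k\oplus V_{k+2}$ with $k$ odd, and let $x$ be a non-zero equivariant bilinear map $V_k\times V_{k+2}\to\fg$. Here $B^D=0$, and $\theta(x)\ne0$ by Lemma \ref{multi}. So the joint invariants of two binary forms of consecutive odd degrees always have projective modules that are not stably free.

\subsection{The group $SO(3,\bbbc)$}

The modules above do not factor through $SO(3,\bbbc)\cong SL(2,\bbbc)/\{\pm1\}$, and this group needs an example of its own. Let $W\cong V_4$ be the space of symmetric traceless $3\times3$ matrices, on which $SO(3,\bbbc)$ acts by conjugation.

\begin{prop}\label{so3} The ring $\bbbc[W\oplus W\oplus W]^{SO(3,\bbbc)}$ has projective modules that are not stably free.
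\end{prop}

\pf We regard $B=W^{\oplus3}$ as an $SL(2,\bbbc)$-module and identify $\fg$ with the skew-symmetric $3\times3$ matrices. This only multiplies the trace form by a non-zero constant. Put
\[ x(a,b,c)=abc-cba\in\fg\, ,\qquad a,b,c\in W\, .\]
This element of $\cA_G(B)$ is linear in $a$. It vanishes on $B^D$, because $W^D$ is a line. By Theorem \ref{sl2} it suffices to show that $\tr(\xi x)\not\in J$. Let
\[ p_1=\tr(\xi abc)\, ,\qquad p_2=\tr(\xi bca)\, ,\qquad p_3=\tr(\xi cab)\, .\]
Transposition gives $\tr(\xi x)=2p_1$. By the Clebsch--Gordan rule, every invariant trilinear form on $W$ is a multiple of $\tr(abc)$. Substituting $[\xi,a]$, $[\xi,b]$ or $[\xi,c]$ for the corresponding argument of this form, we get $p_1-p_2$, $p_2-p_3$ or $p_3-p_1$.

Suppose that $p_1\in J$. By Lemma \ref{multi}, $p_1$ is a linear combination of these three differences. Summing over the cyclic permutations of $a,b,c$ we obtain $p_1+p_2+p_3=0$ identically. Now take
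\[ a={\rm diag}\,(1,1,-2)\, ,\qquad b={\rm diag}\,(1,-1,0)\, ,\qquad c={\bf e}_{12}+{\bf e}_{21}\, ,\]
where the ${\bf e}_{ij}$ are matrix units. Then $abc+bca+cab={\bf e}_{12}-{\bf e}_{21}$. For $\xi={\bf e}_{12}-{\bf e}_{21}$ we get $p_1+p_2+p_3=-2$, which is a contradiction. $\square$

\subsection{Arbitrary reductive groups}

For a commutative ring $C$ let $NK_0(C)$ be the cokernel of the split injection $K_0(C)\to K_0(C[z])$. We need the following elementary fact, known as the homotopy trick of Swan and Weibel.

\begin{lemma}\label{trick} Let $C=\bigoplus_{k\ge0}C_k$ be a graded ring with $C_0=\bbbc$. If $NK_0(C)=0$, then all projective $C$-modules are stably free.
\end{lemma}

\pf If $NK_0(C)=0$, the evaluations at $z=0$ and $z=1$ induce the same map $K_0(C[z])\to K_0(C)$. Compose them with the homomorphism $C\to C[z]$ which sends $c\in C_k$ to $cz^k$. We find that the identity map of $K_0(C)$ factors through $K_0(\bbbc)=\bbbz$. $\square$

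We also use two published theorems.
\begin{description}
\item[\'Etale descent] (van der Kallen \cite{vdk}; for the module structure see \cite{weibel}). For a finitely generated $\bbbc$-algebra $C$ the group $NK_0(C)$ is a $C$-module, naturally in $C$. If $C\to C'$ is \'etale, then $NK_0(C')\cong C'\otimes_CNK_0(C)$.
\item[Slices] (Luna \cite{luna}). Let $p\in B$ have a closed orbit and isotropy subgroup $H$, and let $N$ be an $H$-stable complement to $\fg p$ in $B$. The morphism $N\quot H\to B\quot G$ induced by $\nu\mapsto p+\nu$ is \'etale in a neighbourhood of the image of $0$.
\end{description}

\begin{theorem}\label{main} For a complex reductive group $G$ the following conditions are equivalent.
\begin{enumerate}
\item For every $G$-module $B$, all projective $\bbbc[B]^G$-modules are stably free.
\item The identity component of $G$ is a torus.
\end{enumerate}
\end{theorem}

\pf That the second condition implies the first is shown in the Appendix. Suppose that the identity component is not a torus. Then $G$ has a closed subgroup $H$ isomorphic to $SL(2,\bbbc)$ or to $SO(3,\bbbc)$. By Theorem \ref{cubic} or Proposition \ref{so3}, together with Lemma \ref{trick}, there is an $H$-module $N_0$ with $NK_0(\bbbc[N_0]^H)\ne0$.

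Since $H$ is reductive, the variety $G/H$ is affine. It is therefore isomorphic to a closed orbit $Gp$ in some $G$-module $B_1$, with $G_p=H$. Choose a $G$-module $B_2$ whose restriction to $H$ contains $N_0$, and put $B=B_1\oplus B_2$ and $A=\bbbc[B]^G$. The complement $N$ to $\fg p$ can be chosen to contain $B_2$. Then $N_0$ is a direct summand of $N$, and $\bbbc[N_0]^H$ is a retract of the ring $C=\bbbc[N]^H$. Hence $NK_0(C)\ne0$.

By the slice theorem there is $\varphi\in C$ with $\varphi(0)\ne0$ such that $A\to C[\varphi^{-1}]$ is \'etale. The support of the $C$-module $NK_0(C)$ contains a closed point. By naturality the support is stable under the dilations of $N\quot H$. These contract every point to the image of $0$, so the support meets the set $\varphi\ne0$. Applying \'etale descent twice we get
\[ C[\varphi^{-1}]\otimes_ANK_0(A)\cong NK_0(C[\varphi^{-1}])\cong C[\varphi^{-1}]\otimes_CNK_0(C)\ne0\, .\]
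Thus $NK_0(A)\ne0$, and the ring $A[z]=\bbbc[B\oplus\bbbc]^G$ has a projective module that is not stably free. $\square$

If a module $B$ violates the first condition, then so does every module containing it, because $\bbbc[B]^G$ is a retract of the larger ring of invariants. In particular $B$ can be taken faithful.

\begin{cor} Let $G$ be a connected complex reductive group. All vector bundles on all quotients $B\quot G$ are trivial if and only if $G$ is a torus.
\end{cor}

\pf For a torus, $\bbbc[B]^G$ is the algebra of a finitely generated normal monoid, and projective modules over it are free by \cite{gub}. For any other connected $G$ apply Theorem \ref{main}. $\square$

\appendix

\section{Appendix. Groups whose identity component is a torus}

Let the identity component $G^0$ be a torus, and put $A=\bbbc[B]^G$ and $Y=B\quot G$. We deduce from the literature that $NK_0(A)=0$. By Lemma \ref{trick} this completes the proof of Theorem \ref{main}. We use the following results, in which $\underline\Omega^p_Y$ denotes the $p$-th Du Bois complex of $Y$.
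\begin{enumerate}
\item For a normal finitely generated $\bbbc$-algebra $A$ with spectrum $Y$, the group $NK_0(A)$ is a direct sum of copies of the groups $H^i_{cdh}(Y,\Omega^i_{/\bbbq})$, $i\ge1$ \cite{chww2}.
\item For a complex variety $Y$, the group $H^i_{cdh}(Y,\Omega^p_{/\bbbc})$ is the $i$-th hypercohomology group of $\underline\Omega^p_Y$ \cite{hj}.
\item For a normal toric variety, the complexes $\underline\Omega^p$ are coherent sheaves placed in degree zero \cite[Chapter V]{gnpp}; see also \cite{chww1}.
\item If a finite group $\Gamma$ acts on an affine variety $Z$ with quotient $\pi:Z\to Y$, then $\underline\Omega^p_Y=(\pi_*\underline\Omega^p_Z)^\Gamma$ \cite{dubois}.
\end{enumerate}

The variety $Z=B\quot G^0$ is a normal affine toric variety, and $Y$ is its quotient by the finite group $G/G^0$. The last three results give
\[ H^i_{cdh}(Y,\Omega^p_{/\bbbc})=0\qquad\mbox{for all } i\ge1\, ,\ p\ge0\, .\]
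Varieties are locally smooth in the $cdh$ topology. Hence the $cdh$ sheaf $\Omega^i_{/\bbbq}$ has a finite filtration with quotients $\Omega^k_{\bbbc/\bbbq}\otimes_\bbbc\Omega^{i-k}_{/\bbbc}$. Each quotient is a direct sum of copies of $\Omega^{i-k}_{/\bbbc}$, and $cdh$ cohomology commutes with direct sums. Therefore $H^i_{cdh}(Y,\Omega^i_{/\bbbq})=0$ for $i\ge1$. The ring $A$ is normal, so the first result gives $NK_0(A)=0$.

\begin{thebibliography}{99}

\bibitem{and1} D.F. Anderson, Projective modules over subrings of $k[X,Y]$, {\em Trans. Amer. Math. Soc.} {\bf 240} (1978), 317--328.

\bibitem{and2} D.F. Anderson, Projective modules over subrings of $k[X,Y]$ generated by monomials, {\em Pacific J. Math.} {\bf 79} (1978), 5--17.

\bibitem{bh1} H. Bass, W. Haboush, Linearizing certain reductive group actions, {\em Trans. Amer. Math. Soc.} {\bf 292} (1985), 463--482.

\bibitem{bh2} H. Bass, W. Haboush, Some equivariant $K$-theory of affine algebraic group actions, {\em Comm. Algebra} {\bf 15} (1987), 181--217.

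\bibitem{bhs} H. Bass, A. Heller, R.G. Swan, The Whitehead group of a polynomial extension, {\em Publ. Math. IH\'ES} {\bf 22} (1964), 61--79.

\bibitem{chww1} G. Corti\~nas, C. Haesemeyer, M.E. Walker, C. Weibel, The $K$-theory of toric varieties, {\em Trans. Amer. Math. Soc.} {\bf 361} (2009), 3325--3341.

\bibitem{chww2} G. Corti\~nas, C. Haesemeyer, M.E. Walker, C. Weibel, Bass' $NK$ groups and $cdh$-fibrant Hochschild homology, {\em Invent. Math.} {\bf 181} (2010), 421--448.

\bibitem{chww3} G. Corti\~nas, C. Haesemeyer, M.E. Walker, C. Weibel, $K$-theory of cones of smooth varieties, {\em J. Algebraic Geom.} {\bf 22} (2013), 13--34.

\bibitem{dubois} Ph. Du Bois, Complexe de de Rham filtr\'e d'une vari\'et\'e singuli\`ere, {\em Bull. Soc. Math. France} {\bf 109} (1981), 41--81.

\bibitem{gy} J.H. Grace, A. Young, {\em The Algebra of Invariants}, Cambridge University Press, 1903.

\bibitem{gub} J. Gubeladze, Anderson's conjecture and the maximal monoid class over which projective modules are free, {\em Math. USSR-Sb.} {\bf 63} (1989), 165--180.

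\bibitem{gnpp} F. Guill\'en, V. Navarro Aznar, P. Pascual Gainza, F. Puerta, {\em Hyperr\'esolutions cubiques et descente cohomologique}, Lecture Notes in Math. {\bf 1335}, Springer, 1988.

\bibitem{gurjar} R.V. Gurjar, On a conjecture of C.T.C. Wall, {\em J. Math. Kyoto Univ.} {\bf 31} (1991), 1121--1124.

\bibitem{hj} A. Huber, C. J\"order, Differential forms in the $h$-topology, {\em Algebr. Geom.} {\bf 1} (2014), 449--478.

\bibitem{vdk} W. van der Kallen, Descent for the $K$-theory of polynomial rings, {\em Math. Z.} {\bf 191} (1986), 405--415.

\bibitem{knop} F. Knop, Nichtlinearisierbare Operationen halbeinfacher Gruppen auf affinen R\"aumen, {\em Invent. Math.} {\bf 105} (1991), 217--220.

\bibitem{kraft1} H. Kraft, $G$-vector bundles and the linearization problem, in {\em Group Actions and Invariant Theory}, CMS Conf. Proc. {\bf 10} (1989), 111--123.

\bibitem{kraft2} H. Kraft, Challenging problems on affine $n$-space, {\em Ast\'erisque} {\bf 237} (1996), 295--317.

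\bibitem{lenzing} H. Lenzing, Nilpotente Elemente in Ringen von endlicher globaler Dimension, {\em Math. Z.} {\bf 108} (1969), 313--324.

\bibitem{lm} S. Lombardo, A.V. Mikhailov, Reduction groups and automorphic Lie algebras, {\em Comm. Math. Phys.} {\bf 258} (2005), 179--202.

\bibitem{luna} D. Luna, Slices \'etales, {\em Bull. Soc. Math. France, M\'emoire} {\bf 33} (1973), 81--105.

\bibitem{mmp} M. Masuda, L. Moser-Jauslin, T. Petrie, The equivariant Serre problem for abelian groups, {\em Topology} {\bf 35} (1996), 329--334.

\bibitem{mn} M. Masuda, T. Nagase, Equivariant algebraic vector bundles over adjoint representations, {\em Osaka J. Math.} {\bf 32} (1995), 701--708.

\bibitem{mp} M. Masuda, T. Petrie, Stably trivial equivariant algebraic vector bundles, {\em J. Amer. Math. Soc.} {\bf 8} (1995), 687--714.

\bibitem{ps} N. Pavic, E. Shinder, $K$-theory and the singularity category of quotient singularities, {\em Ann. K-Theory} {\bf 6} (2021), 381--424.

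\bibitem{quillen} D. Quillen, Projective modules over polynomial rings, {\em Invent. Math.} {\bf 36} (1976), 167--171.

\bibitem{schwarz} G.W. Schwarz, Exotic algebraic group actions, {\em C. R. Acad. Sci. Paris} {\bf 309} (1989), 89--94.

\bibitem{srinivas} V. Srinivas, Vector bundles on the cone over a curve, {\em Compositio Math.} {\bf 47} (1982), 249--269.

\bibitem{suslin} A.A. Suslin, Projective modules over polynomial rings are free, {\em Dokl. Akad. Nauk SSSR} {\bf 229} (1976), 1063--1066.

\bibitem{weibel} C. Weibel, Module structures on the $K$-theory of graded rings, {\em J. Algebra} {\bf 105} (1987), 465--483.

\end{thebibliography}

\end{document}
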